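\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal E}
\newcommand{\bB}{\mathbf B}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\hi}{\mathrm{high}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Logarithmic Delocalization of the Six-Vertex Model\\ at Nonzero Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The six-vertex model is a distribution on the Eulerian orientations of the square lattice, with three weights $a,b,c$ and anisotropy $\Delta=(a^2+b^2-c^2)/2ab$. Each orientation determines a height function. For $\Delta<1$, this random surface is predicted to have logarithmic fluctuations at every nonzero, non-extremal slope, even when the flat surface is rigid. We prove the lower bound for all weights with $\Delta\le 1/2$: at every such slope, the height difference between two sites of a row at distance $n$ has variance $\Omega(\log n)$, uniformly on cylinders and in their infinite-volume limits. This range includes square ice and the whole antiferroelectric phase. For $1/2<\Delta<1$ we prove a weaker quantitative form of delocalization. For uniform Eulerian orientations of the square and triangular lattices we obtain the logarithmic bound in every direction. The proofs use tower moves, which were designed to bound the mixing times of Markov chains, in place of a continuous symmetry.
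\end{abstract}

\section{Introduction}

A two-dimensional random surface with integer heights can be rigid when it lies flat, but it is widely expected to become rough as soon as it is tilted. In this paper we study this question for random Eulerian orientations in two settings, the uniform distribution on a torus and the weighted six-vertex model on a cylinder. We show that tilted surfaces are \emph{logarithmically delocalized}: the variance of a height difference grows at least like the logarithm of the distance. Our main tool comes from the analysis of sampling algorithms, in particular from the tower chain of Miracle, Randall, Streib and Tetali~\cite{mrst} for 3-orientations.

\subsection{Eulerian orientations and height functions}

A \emph{height function} on a graph assigns an integer to each site so that adjacent sites differ by exactly one. We identify height functions that differ by a constant. Height functions on $\Z^2$ correspond to Eulerian orientations of the dual square lattice, by directing each dual edge so that the higher site is on its left. In the same way, height functions on the hexagonal lattice correspond to Eulerian orientations (that is, 3-orientations) of the triangular lattice.

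In the \emph{six-vertex model}, the unit square with lower left corner $(x,y)$ has weight
$$a \ \text{ if } h(x+1,y+1)\ne h(x,y),\qquad b\ \text{ if } h(x,y+1)\ne h(x+1,y),\qquad c\ \text{ otherwise},$$
where $a,b,c>0$. The first two cases exclude each other. The weight of $h$ is the product of the weights of its squares, and we set $\Delta=(a^2+b^2-c^2)/2ab$. The uniform case $a=b=c$, called square ice, has $\Delta=1/2$. For large $c$ the model describes a crystal surface at low temperature~\cite{vb}. The \emph{slope} $s=(s_1,s_2)$ is the mean gradient of $h$. For $\Delta<1$ and nonzero $s\in(-1,1)^2$, the fluctuations are predicted to be those of a Gaussian free field, and in particular to have logarithmic variance.

The case $s=0$ has been studied extensively. Square ice is delocalized~\cite{sh,cpst} with logarithmic variance~\cite{dhlrr}. The variance is also logarithmic for $a=b=1\le c\le 2$~\cite{dkmo}; see \cite{gl} for $a\neq b$ and \cite{la} for the hexagonal lattice. For $\Delta<-1$ the flat surface has bounded variance~\cite{gp}. The logarithmic bounds rest on crossing estimates for level sets, which use symmetries that a tilt destroys.

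Much less is known for $s\ne 0$. Sheffield~\cite{sh} proved that tilted states are rough for a class of models that includes square ice, but his argument gives no rate. Logarithmic growth is known at $\Delta=0$, where the model is a dimer model~\cite{kos}, and for small perturbations of that point~\cite{gmt}. For the related solid-on-solid models, it is known at high temperature~\cite{os} and, with an added potential, at low temperature~\cite{ll}. To our knowledge, no logarithmic lower bound was known for tilted states with $\Delta<1$ outside the perturbative range, even for square ice.

\subsection{Results}

We work with the standard transfer matrix states of the model in a field~\cite{syy}. Let $\mu_{N,s}$ be the six-vertex measure of slope $s$ on the infinite cylinder whose rows have length $N$. It is defined in Section~\ref{background} for every $s\in(-1,1)^2$ such that $Ns_1$ is an integer with the parity of $N$. Our main result is the following.

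\begin{Theorem}\label{main}
Let $a,b,c>0$ satisfy $\Delta\le 1/2$, and let $\delta>0$. There are $\kappa>0$ and $n_0$ such that, if $\delta\le\max(|s_1|,|s_2|)\le 1-\delta$ and $n_0\le n\le N/2$, then under $\mu_{N,s}$
$$\Var\big(h(n,0)-h(0,0)\big)\ \ge\ \kappa\log n .$$
\end{Theorem}

\noindent The slope $0$ must be excluded, since the flat surface is rigid for $\Delta<-1$. We do not require the usual monotonicity condition $c\ge\max(a,b)$. The bound passes to the plane, where it spreads from one row to almost all sites.

\begin{Corollary}\label{plane}
Let $\Delta\le1/2$ and $s\in(-1,1)^2\setminus\{0\}$. Every weak limit of measures $\mu_{N,s'}$ with $N\to\infty$ and $s'\to s$ is a translation-invariant Gibbs measure of slope $s$ that satisfies the bound of Theorem~\ref{main} for all $n\ge n_0$. For each $\alpha>0$, it also satisfies $\Var(h(z)-h(0))\ge \frac{\alpha\kappa}{4}\log n$ for all but $O(n^{1+\alpha})$ sites $z\in[-n,n]^2$.
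\end{Corollary}

\noindent There is also a consequence for quantum spin chains. Taking $\Delta=-1$ and $N$ even, it covers the magnetized Heisenberg antiferromagnet.

\begin{Corollary}\label{xxz}
Let $\Delta\le 1/2$ and $\delta\le |m|/N\le 1-\delta$. In the ground state of the XXZ Hamiltonian $-\sum_{i\in\Z/N\Z}(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1}+\Delta\sigma^z_i\sigma^z_{i+1})$ in the sector $\sum_i\sigma_i^z=m$, the variance of $\sigma^z_1+\dots+\sigma^z_n$ is at least $\kappa\log n$ for $n_0\le n\le N/2$.
\end{Corollary}

Next, we consider the remaining non-ferroelectric weights. The condition $\Delta\le1/2$ is used only to show that long monotone stretches of a row are rare. Without it we still obtain delocalization, in a weaker form.

\begin{Theorem}\label{third}
Let $a,b,c>0$ satisfy $\Delta<1$, and let $\delta>0$. There is $\kappa>0$ such that, if $\delta\le\max(|s_1|,|s_2|)\le 1-\delta$ and $N\ge32$, then under $\mu_{N,s}$
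$$\max_{1\le n\le N/2}\ \E\,\big|h(n,0)-h(0,0)-s_1n\big|^3\ \ge\ \kappa(\log N)^{3/5}.$$
\end{Theorem}

Finally, for the uniform distribution we can treat all directions and include the slope $0$. Let $\Gamma$ be the group of translations of the square or hexagonal lattice. Call $s$ \emph{$\delta$-admissible} if $|s\cdot z|\le(1-\delta)\dist(p,p+z)$ for all sites $p$ and all $z\in\Gamma$. Let $\Psi_N(s)$ be the set of height functions with $h(p+Nz)=h(p)+Ns\cdot z$ for all $z\in \Gamma$. These are the Eulerian orientations of a torus with a prescribed flux in each direction.

\begin{Theorem}\label{uniform}
For each $\delta>0$ there are $\kappa>0$ and $n_0$ with the following property. Let $s$ be $\delta$-admissible for the square or hexagonal lattice, and let $h$ be uniform on a nonempty set $\Psi_N(s)$. If $p$ and $q$ are at distance $n\ge n_0$ on the torus, then
$$\Var\big(h(p)-h(q)\big)\ge\kappa\log n.$$
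\end{Theorem}

\subsection{Techniques}

Towers were introduced by Luby, Randall and Sinclair~\cite{lrs}. When a local move is blocked, one follows the obstruction along a path and moves the whole path at once. The chain of~\cite{mrst} indexes each tower by its first face and reverses it with probability inversely proportional to its length. The lengths then cancel, and a local count shows that gains and losses balance.

We use this balance for a different purpose. If towers are only raised, at rates that do not decay with their length, the balance says that the distribution of the gradient is preserved while the surface drifts upward. (For dimers, growth processes of this kind are studied in~\cite{to}.) A drift that preserves the measure acts like a continuous symmetry. Applying it at a slowly varying rate gives a version of the Bogoliubov inequality used by Mermin and Wagner~\cite{mw}, and this proves Theorem~\ref{uniform}.

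For general weights we restore the balance by counting towers with signs. The resulting identity is a form of Sutherland's infinitesimal Yang--Baxter relation~\cite{su}. The associated dynamics is essentially that of Borodin and Bufetov~\cite{bb}, who conjectured that their chain has a nontrivial drift; see also~\cite{np}. Because of the signs, the main obstacle is to show that the drift is not zero. We prove that it equals the derivative of the vertical slope along a curve of weights, and that the vertical slope is not constant on this curve. So the drift is nonzero for \emph{some} weights on the curve. This suffices, because by Baxter's commutation of transfer matrices~\cite{ba} the distribution of a row is the same along the whole curve. We prove all the identities needed for Theorems~\ref{main}, \ref{third} and~\ref{uniform} directly, and the Bethe ansatz is not used.

\section{Preliminaries}

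Throughout, $C$ denotes a positive constant that depends only on $\delta$ and the weights in the theorem being proved, and may change from line to line. Sums over sites run over the torus or cylinder, and every change to a height function is repeated periodically. A \emph{local function} is a function of $h$ that is unchanged by adding a constant to $h$ and, on the cylinder, depends on finitely many rows.

We first record a concentration bound. The argument is due to Cohn, Elkies and Propp~\cite{cep}.

\begin{Lemma}\label{azuma}
Consider the height functions with prescribed increments around a torus or a finite cylinder. Let $h$ have probability proportional to $w(h)>0$, where $w(h\vee h')\,w(h\wedge h')\ge w(h)\,w(h')$ whenever $h-h'$ is even. If $\dist(p,q)\le k$, then $X=h(q)-h(p)$ satisfies
$$\Pr(|X-\E X|\ge\lambda)\le 2e^{-\lambda^2/8k}.$$
\end{Lemma}

\begin{proof}
Set $h(p)=0$ and reveal the heights along a shortest path to $q$. At each step there are at most two possibilities $\xi\le\xi'$ for the revealed values, and $\xi'\le\xi+2$. Holley's criterion~\cite{ho,ad} states that, on a finite distributive lattice, $\pi'$ stochastically dominates $\pi$ if $\pi'(h\vee h')\pi(h\wedge h')\ge\pi(h)\pi'(h')$ for all $h,h'$. Applied to the conditional distributions, it gives
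$$\E[h(q)\mid\xi]\ \le\ \E[h(q)\mid\xi']\ \le\ \E[h(q)\mid\xi]+2 .$$
So the martingale increments are at most $2$, and Azuma's inequality applies.
\end{proof}

Next we state the form of Bogoliubov's inequality that we use. Suppose that for each site $q$ we have a linear operator $G_q$ on local functions with $G_q1=0$, and that for each $f$ only finitely many $G_qf$ are nonzero. For a finitely supported function $\phi$ on the sites, let $G_\phi=\sum_q\phi(q)G_q$.

\begin{Lemma}\label{bog}
Suppose that $D=\sum_p d_p$ is a finite sum of local functions and that, for all local $f$,
$$\text{\rm (i)}\ \ \E[G_\phi f]=-\E[fD],\qquad\qquad \text{\rm (ii)}\ \ \sum_q\E[G_qf]=0 .$$
Then every local $f$ satisfies
$$\big(\E[G_\phi f]\big)^2\le A\cdot\Var(f),\qquad\text{where }\ A=\sum_{p,q}|\phi(q)-\phi(p)|\ \E|G_qd_p| .$$
\end{Lemma}

\begin{proof}
Taking $f=1$ in (i) gives $\E D=0$, so $(\E[G_\phi f])^2\le\Var(f)\,\E[D^2]$ by Cauchy--Schwarz. Using (i) for $D$ and then (ii) for each $d_p$,
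\[\E[D^2]=-\sum_{p,q}\phi(q)\,\E[G_qd_p]=-\sum_{p,q}(\phi(q)-\phi(p))\,\E[G_qd_p]\le A.\qedhere\]
\end{proof}

Let $\cE(\phi)$ be the sum of $(\phi(p)-\phi(q))^2$ over all edges $pq$, and let $\cE_Q(\phi)$ be the sum over the edges inside a set $Q$. If any two sites of $Q$ are joined by a path of length at most $\ell$ in $Q$, then by Cauchy--Schwarz
\begin{equation}\label{osc}
\max_{p,q\in Q}(\phi(p)-\phi(q))^2\le\ell\,\cE_Q(\phi).
\end{equation}
For $n\ge16$, the \emph{cutoff of radius $n$} at a site $p$ is the function $\phi$ that equals $1$ within distance $\sqrt n$ of $p$, equals $0$ at distance $n/2$ or more, and is affine in the logarithm of the distance in between. There are $O(r)$ edges at distance $r$ from $p$, and $\phi$ changes by $O(1/(r\log n))$ across each of them. Hence
\begin{equation}\label{cutoff}
\cE(\phi)\le C/\log n .
\end{equation}

\section{Uniform Eulerian orientations of a torus}

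We begin with Theorem~\ref{uniform}, where the method is simplest. Let $h$ be uniform on $\Psi_N(s)$, and let $\nu\in\{3,4\}$ be the degree of the lattice.

\subsection{The towers balance}

An \emph{up-tower} is a path $p_1,\dots,p_k$ along which $h$ decreases, such that every edge leaving the path leads to a higher site. A \emph{down-tower} is an up-tower of $-h$. We say that the tower \emph{begins} at $p_1$ and \emph{ends} at $p_k$. At most one tower begins at each site. The \emph{rate} of a tower is $\nu$ if $k=1$ and $\nu-2$ if $k\ge2$. On the hexagonal lattice these are the towers of~\cite{mrst}, and the rates $3$ and $1$ are their probabilities $1/2$ and $1/(6k)$ multiplied by $6k$.

Since $s$ is admissible, a monotone path cannot contain two sites that differ by a period. An up-tower contains every lower neighbor of each of its sites, so it is also not adjacent to any of its periodic copies. Hence adding $2$ to the heights on an up-tower gives an element of $\Psi_N(s)$ in which the reversed path is a down-tower of the same rate. This is a bijection between height functions with a marked up-tower and height functions with a marked down-tower.

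Let $\rho_p^+$ and $\rho_p^-$ be the rates of the up-tower and the down-tower beginning at $p$, where a missing tower has rate $0$.

\begin{Lemma}\label{balance1}
We have $\rho_p^+-\rho_p^-=\sum_{q\sim p}J(p,q)$, where $J(p,q)=-J(q,p)$ is bounded and is determined by the heights within distance $2$ of $p$.
\end{Lemma}

\begin{proof}
Let $\nabla^2h(p)=\sum_{q\sim p}(h(q)-h(p))$. If an up-tower begins at $p$, its rate is $\nabla^2h(p)$. Conversely, suppose $\nabla^2h(p)>0$, so that $p_1=p$ has at most one lower neighbor. Follow lower neighbors $p_2,p_3,\dots$ for as long as they are unique. This produces an up-tower unless we reach a site with two or more lower neighbors.

On the square lattice that never happens. The two neighbors of $p_{i+1}$ in the direction perpendicular to $p_ip_{i+1}$ are adjacent to higher neighbors of $p_i$, so they are higher than $p_{i+1}$. Together with the same argument for $-h$, this shows that $\rho_p^+-\rho_p^-=\nabla^2h(p)$. We take $J(p,q)=h(q)-h(p)$.

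On the hexagonal lattice we argue as in~\cite{mrst}. If $p_i$ had two lower neighbors for some $i\ge3$, the hexagon containing $p_{i-2},p_{i-1},p_i$ would have four consecutive descents, which is impossible. So the tower fails exactly when $p_2$ has two lower neighbors. Set $\chi(p,q)=1$ and $\chi(q,p)=-1$ if $q$ is the only lower neighbor of $p$ and $p$ is the only higher neighbor of $q$, and set $\chi=0$ on all other edges. Then $J(p,q)=h(q)-h(p)-\chi(p,q)$ works.
\end{proof}

Let $h^q$ be the result of raising the up-tower that begins at $q$ (or $h$ itself if there is none), and define
$$G_qf(h)=\rho_q^+\,\big(f(h^q)-f(h)\big).$$
Let $\bar p$ be the end of the down-tower that begins at $p$. By the bijection above, condition (i) of Lemma~\ref{bog} holds with $D=\sum_p(\phi(p)\rho_p^+-\phi(\bar p)\rho_p^-)$. By Lemma~\ref{balance1}, $D=\sum_pd_p$, where
$$d_p=\frac12\sum_{q\sim p}J(p,q)\big(\phi(p)-\phi(q)\big)+\rho_p^-\big(\phi(p)-\phi(\bar p)\big).$$
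For $\phi\equiv1$ we get $D=0$, which is condition (ii).

\subsection{The variance is at least logarithmic}

\noindent{\em Proof of Theorem~\ref{uniform}.}
Let $K_p$ be the largest $k$ such that some lattice site $q$ within distance $k$ of $p$ has $|h(q)-h(p)|\ge k-2$. By translation invariance and admissibility, $|\E[h(q)-h(p)]|\le(1-\delta)\dist(p,q)+2$. Lemma~\ref{azuma} and a union bound therefore give
\begin{equation}\label{tail1}
\Pr(K_p\ge k)\le Ce^{-k/C}.
\end{equation}
A move changes height differences by at most $2$. So a monotone path starting at $p$ has at most $K_p$ edges, both in $h$ and in every $h^q$.

First we bound the quantity $A$ of Lemma~\ref{bog}. Fix $p,q$ and let $\ell=K_p+K_q+2$. The value of $d_p$ is determined by the heights within distance $K_p+2$ of $p$, and the move at $q$ changes heights only within distance $K_q$ of $q$. Hence $G_qd_p=0$ unless $q$ lies in the ball $Q(p,\ell)$ of radius $\ell$ about $p$. If it does, then \eqref{osc} gives $|\phi(q)-\phi(p)|\,|G_qd_p|\le C\ell\,\cE_{Q(p,\ell)}(\phi)$. Summing over the values of $\ell$ and the $O(\ell^2)$ choices of $q$, and using \eqref{tail1},
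$$A\ \le\ C\sum_{\ell\ge1}\ell^3e^{-\ell/C}\sum_p\cE_{Q(p,\ell)}(\phi)\ \le\ C\,\cE(\phi).$$

Next, define the \emph{drift} $j$ to be twice the expected total rate of the up-towers containing a given site. It does not depend on the site, by condition (ii) applied to a height difference. Descending from $p$, we reach a local minimum within distance $K_p$. By \eqref{tail1}, some site is therefore a local minimum with probability at least $1/C$. A local minimum is an up-tower, so $j\ge1/C$.

Finally, let $p,q$ be as in the theorem, let $f=h(p)-h(q)$, and let $\phi$ be the cutoff of radius $n$ at $p$. A tower with at most $\sqrt n$ sites begins where $\phi=1$ if it contains $p$, and where $\phi=0$ if it contains $q$. By \eqref{tail1}, $\E[G_\phi f]\ge j-Ce^{-\sqrt n/C}$, which is at least $j/2$ for large $n$. Lemma~\ref{bog} and \eqref{cutoff} now give $\Var(f)\ge(\log n)/C$.
\qed

\section{The six-vertex model on a cylinder}

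We now turn to general weights with $\Delta<1$. Rescaling the weights does not change the model, so we take $c=1$. Then
\begin{equation}\label{curve}
a^2+b^2-2\Delta ab=1 .
\end{equation}

\subsection{Background on the transfer matrix}\label{background}

Fix $N$ and $m=Ns_1$, where $|m|<N$ and $m\equiv N \pmod 2$. A \emph{row} is a height function $g$ on $\Z$ with $g(x+N)=g(x)+m$. A row $g'$ can be placed above $g$ if $|g'-g|\equiv1$. In that case let $W(g,g')$ be the product of the weights of the $N$ squares between them, and let $\sigma(g,g')=\sum_{x=1}^N(g'(x)-g(x))$. For a \emph{field} $V\in\mathbb R$, the transfer matrix is indexed by classes of rows modulo constants:
$$T([g],\eta')=\sum_{g'\in\eta',\ |g'-g|\equiv 1}W(g,g')\,e^{V\sigma(g,g')} .$$
Its diagonal is positive. It is irreducible, since $g'$ can be $g+1$ with any one local maximum lowered by $2$, or $g-1$ with any one local minimum raised by $2$. Let $\Lambda$ be its Perron eigenvalue, and let $\psi_L,\psi_R$ be positive left and right eigenvectors with $\psi_L\cdot\psi_R=1$. The \emph{cylinder measure} gives consecutive rows $g_k,\dots,g_l$, taken modulo a common constant, the probability
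\begin{equation}\label{measure}
\Lambda^{-(l-k)}\ \psi_L([g_k])\ \prod_{y=k}^{l-1}W(g_y,g_{y+1})\,e^{V\sigma(g_y,g_{y+1})}\ \psi_R([g_l]).
\end{equation}
We write $h(x,y)=g_y(x)$. This measure is translation invariant. Its horizontal slope is $s_1$ and its vertical slope is $\E[\sigma(g_0,g_1)]/N=N^{-1}\partial_V\log\Lambda$.

We use two standard facts. First, $\Lambda$ lies between the smallest and largest row sums of $T$. Second, $\log\Lambda=\lim_k\frac1k\log\operatorname{tr}T^k$ is a convex function of $(V,\log a,\log b)$. Since $g'=g\pm1$ is always allowed, the first fact gives $\big|N^{-1}\log\Lambda-|V|\big|\le C$. The vertical slope is thus a nondecreasing analytic function of $V$, and by convexity its product with $V$ is at least $|V|-C$. So each $s_2\in(-1,1)$ is attained at a unique $V$, which defines $\mu_{N,s}$, and
\begin{equation}\label{field}
|V|\le C\qquad\text{whenever } |s_2|\le1-\delta .
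\end{equation}

From now on we keep $N$, $m$, $V$ and $\Delta$ fixed, and let $(a,b)$ move along the curve \eqref{curve}. Since $\Delta<1$, its positive part is parametrized by $\theta=\log(a/b)\in\mathbb R$. We write $\theta_0$ for the parameter of the original weights. A dot denotes the derivative along the vector field
$$\dot a=b-\Delta a,\qquad \dot b=\Delta b-a ,$$
which is tangent to the curve and has $\dot\theta=1/(ab)$.

\subsection{Signed towers balance}

Let $e_1,e_2$ be the unit vectors. \emph{Bond} $z$ is the horizontal edge from $z$ to $z+e_1$. Its \emph{sign} is $\varepsilon_z=h(z+e_1)-h(z)$, and its \emph{weight} is the product of the weights of the two squares containing it. A \emph{run} is a maximal interval of bonds of equal sign in a row, and its \emph{length} is its number of bonds. Since $|m|<N$, every run has length less than $N$.

Call a site \emph{low} if both of its vertical neighbors are higher, and \emph{high} if both are lower. Any other site has type $\uparrow$ or $\downarrow$, according to whether $h$ increases or decreases upward through it. A lower horizontal neighbor of a low site is again low.

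Suppose the lower end of bond $z$ is low. The \emph{up-tower of $z$} consists of this end and all the sites further downhill in the run of $z$. Its \emph{last bond} $z'$ is the bond just beyond the bottom of the run. Every edge leaving the tower leads to a higher site, so adding $2$ on the tower gives a height function $h^z$. Define
$$r_z^+=\frac{\text{weight of bond $z$ in }h^z}{\text{weight of bond $z$ in }h}.$$
Symmetrically, if the higher end of $z$ is high, the \emph{down-tower of $z$} consists of this end and all the sites further uphill in the run. We denote its last bond by $\bar z$, and we let $r_z^-$ be the factor by which lowering this tower multiplies the weight of bond $z$. We set $r_z^\pm=0$ if the tower does not exist.

Raising the up-tower of $z$ reverses the signs of $z$ and $z'$ and of no other bond. In $h^z$, the same sites form the down-tower of $z'$, and its last bond is $z$. So $(h,z)\mapsto(h^z,z')$ is a bijection from marked up-towers to marked down-towers, and $\varepsilon_{z'}(h^z)=\varepsilon_z(h)$. A bond inside the tower has weight $ab$ both before and after the move. Let $\pi$ be the probability \eqref{measure} for a window of rows that has the tower's row in its interior. The move does not change the product of the field factors, so only the bonds $z$ and $z'$ contribute to $\pi(h^z)/\pi(h)$. Therefore
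\begin{equation}\label{db}
\pi(h)\,r_z^+(h)=\pi(h^z)\,r_{z'}^-(h^z).
\end{equation}

Let $F_z=1$ if the site $z$ is low or high, and $F_z=0$ otherwise. Let $B_z$ be the logarithmic derivative of the weight of the square with lower left corner $z$. That is, $B_z$ equals $b/a-\Delta$, $\Delta-a/b$ or $0$ for a square of type $a$, $b$ or $c$, respectively.

\begin{Lemma}\label{balance2}
For every bond $z$,
$$\varepsilon_z(r_z^+-r_z^-)=B_z-B_{z-e_2}+\Delta\,(F_z-F_{z+e_1}).$$
\end{Lemma}

\begin{proof}
Reflecting in a vertical line and exchanging $a$ with $b$ changes the sign of both sides, so we may assume $\varepsilon_z=1$. There are nine cases.
$$
\begin{array}{cc|cc|cc}
z & z+e_1 & \text{square above} & \text{square below} & r_z^+ & r_z^-\\ \hline
\lo & \lo & a & b & 1/(ab) & 0\\
\hi & \hi & b & a & 0 & 1/(ab)\\
\lo & \hi & c & c & ab & ab\\
\lo & \uparrow & a & c & b/a & 0\\
\lo & \downarrow & c & b & a/b & 0\\
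\uparrow & \hi & c & a & 0 & b/a\\
\downarrow & \hi & b & c & 0 & a/b\\
\uparrow & \uparrow & a & a & 0 & 0\\
\downarrow & \downarrow & b & b & 0 & 0
\end{array}
$$
In the first two cases the identity reads $1/(ab)=b/a+a/b-2\Delta$, which is \eqref{curve}. In the others it follows at once from the definition of $B$.
\end{proof}

Now define
$$G_zf(h)=\varepsilon_z\,r_z^+\,\big(f(h^z)-f(h)\big).$$
These rates may be negative, which Lemma~\ref{bog} allows. By \eqref{db}, condition (i) of that lemma holds with $D=\sum_z\varepsilon_z(\phi(z)r_z^+-\phi(\bar z)r_z^-)$. Using Lemma~\ref{balance2} and summing by parts, we get $D=\sum_zd_z$, where
\begin{equation}\label{dz}
d_z=B_z\big(\phi(z)-\phi(z+e_2)\big)+\Delta F_z\big(\phi(z)-\phi(z-e_1)\big)+\varepsilon_zr_z^-\big(\phi(z)-\phi(\bar z)\big).
\end{equation}
Let $\bB_y=\sum_{x=1}^NB_{(x,y)}$, which is the logarithmic derivative of $W(g_y,g_{y+1})$. When $\phi$ is the indicator of row $y$, condition (i) becomes
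\begin{equation}\label{row}
\sum_{z\text{ in row }y}\E[G_zf]=-\E\big[f\,(\bB_y-\bB_{y-1})\big].
\end{equation}

\begin{Lemma}\label{commute}
\begin{enumerate}
\item[(a)] The vectors $\psi_L,\psi_R$ can be chosen independent of $\theta$. In particular, the distribution of a single row does not depend on $\theta$.
\item[(b)] The conditional expectation of $\bB_y$ given the rows $\le y$ is $\dot\Lambda/\Lambda$. The same holds given the rows $\ge y+1$.
\item[(c)] Condition (ii) of Lemma~\ref{bog} holds.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply \eqref{row} with $y=0$ to the indicator $f$ of the event that $[g_{-1}]=\eta$ and $[g_1]=\eta'$. The left side vanishes, and the right side is $-\Lambda^{-2}\psi_L(\eta)\,(T\dot T-\dot TT)(\eta,\eta')\,\psi_R(\eta')$. Hence $\dot T$ commutes with $T$. Since $\Lambda$ is a simple eigenvalue and $\dot\Lambda=\psi_L\dot T\psi_R$, it follows that
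$$\dot T\psi_R=\dot\Lambda\psi_R,\qquad \psi_L\dot T=\dot\Lambda\psi_L .$$
By \eqref{measure}, these two equations are (b).

Normalize $\psi_R$ to have sum $1$. Differentiating $T\psi_R=\Lambda\psi_R$ now gives $T\dot\psi_R=\Lambda\dot\psi_R$. So $\dot\psi_R$ is a multiple of $\psi_R$ with sum $0$, and therefore vanishes. Likewise $\dot\psi_L$ is a multiple of $\psi_L$ orthogonal to $\psi_R$, so it vanishes. This proves (a).

For (c), let $f$ depend on rows $k,\dots,l$ and sum \eqref{row} over these rows. The result is $-\E[f(\bB_l-\bB_{k-1})]$, which is $0$ by (b).
\end{proof}

\subsection{The drift does not vanish identically}

Let $k_z$ be the number of sites in the up-tower of $z$. Define the \emph{drift} by
$$j(\theta)=2\,\E[\varepsilon_zr_z^+k_z],$$
which does not depend on $z$. Let $v(\theta)$ be the vertical slope at parameter $\theta$, so that $v(\theta_0)=s_2$.

\begin{Lemma}\label{drift}
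We have $j=\dot v$. If $\delta\le\max(|s_1|,|s_2|)\le1-\delta$, then there is $\theta_*$ with $|\theta_*|\le C$ and $|j(\theta_*)|\ge1/C$.
\end{Lemma}

\begin{proof}
Apply \eqref{row} with $y=0$ and $f=\sigma=\sigma(g_0,g_1)$. Raising the up-tower of a bond $z$ in row $0$ decreases $\sigma$ by $2k_z$. By Lemma~\ref{commute}(b),
$$Nj=\E[\sigma\,\bB_0]-\E[\sigma]\,\dot\Lambda/\Lambda .$$
By \eqref{measure} and Lemma~\ref{commute}(a), the right side is the derivative of $\E[\sigma]=Nv$. So $j=\dot v$.

Next we locate $v$ near the two ends of the curve. The difference $h(0,1)-h(1,0)$ has mean $v-s_1$, and it vanishes unless the square at the origin has type $b$. Hence $|v-s_1|\le2p_b$, where $p_b$ is the probability of that type. Let $\theta>0$, and let $\Lambda'$ be the Perron eigenvalue after $b$ is replaced by $be^\theta=a$. Since $Np_b$ is the partial derivative of $\log\Lambda$ in $\log b$, convexity gives
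$$Np_b\,\theta\ \le\ \log\Lambda'-\log\Lambda .$$
Bounding row sums, $\Lambda'\le(2\max(a,1)e^{|V|})^N$. Also $\Lambda\ge(\min(a,1)e^{-|V|})^N$, because placing $g'(x)=g(x+1)$ above $g$ creates no square of type $b$. For $\theta>0$, the weight $a=(1+e^{-2\theta}-2\Delta e^{-\theta})^{-1/2}$ lies between two positive constants. With \eqref{field}, this gives $p_b\le C/\theta$. The same argument applies to $h(1,1)-h(0,0)$ and the squares of type $a$. Thus, uniformly in $N$,
$$|v(\theta)-s_1|\le C/\theta\qquad\text{and}\qquad|v(-\theta)+s_1|\le C/\theta\qquad\text{for all }\theta>0 .$$

One of $|s_2-s_1|$ and $|s_2+s_1|$ is at least $\delta$. Therefore some $\theta_1$ with $|\theta_1|\le C$ has $|v(\theta_1)-v(\theta_0)|\ge\delta/2$. The mean value theorem gives $\theta_*$ between $\theta_0$ and $\theta_1$ with $|v'(\theta_*)|\ge1/C$. Since $j=v'/(ab)$, the lemma follows.
\end{proof}

\subsection{A nonzero drift forces large fluctuations}

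Let $K$ be the length of the run containing a given bond, and let $M=\E[K^3]$.

\begin{Lemma}\label{key}
Let $\Delta<1$ and $\delta\le\max(|s_1|,|s_2|)\le1-\delta$. There is a constant $C_0$ such that, if $16\le n\le N/2$ and $n\ge C_0M$, then under $\mu_{N,s}$
$$\Var\big(h(n,0)-h(0,0)\big)\ \ge\ \frac{\log n}{C_0M}.$$
\end{Lemma}

\begin{proof}
Both the variance and $M$ depend only on the distribution of one row. By Lemma~\ref{commute}(a), we may therefore work at the parameter $\theta_*$ of Lemma~\ref{drift}. There $|j|\ge1/C$, and $r_z^\pm$ and $|B_z|$ are at most $C$.

First we show that the quantity $A$ of Lemma~\ref{bog} satisfies
\begin{equation}\label{Abound}
A\le CM\,\cE(\phi).
\end{equation}
Fix $h$ and bonds $z,w$ with $G_wd_z(h)\ne0$. By \eqref{dz}, $d_z$ is determined by the heights within $\ell^\infty$-distance $1$ of the run of $z$. The move at $w$ changes heights only on the run of $w$. So these two runs are within $\ell^\infty$-distance $1$ of each other.

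The move reverses the signs of just two bonds, so the run of $z$ in $h^w$ meets at most five runs of $h$. It is therefore covered by the run of $z$ in $h$ together with the four runs on each side. Let $I$ be a longest run among these nine and the run of $w$, and let $\ell$ be its length. Let $Q_I$ be the set of sites within horizontal distance $20\ell$ and vertical distance $2$ of the left end of $I$. Then $Q_I$ contains $w$ and every site at which $\phi$ is evaluated in $d_z(h)$ or $d_z(h^w)$. By \eqref{osc},
$$|\phi(w)-\phi(z)|\,|G_wd_z|\ \le\ C\ell\,\cE_{Q_I}(\phi).$$
Charge the pair $(z,w)$ to $I$. Since $Q_I$ has $O(\ell)$ sites, $O(\ell^2)$ pairs are charged to $I$, and together they contribute at most $C\ell^3\cE_{Q_I}(\phi)$. A run of length $\ell$ has its left end at a given site with probability $\Pr(K=\ell)/\ell$. A given edge lies in $Q_I$ for $O(\ell)$ positions of that left end. Taking expectations, we get $A\le C\sum_\ell\ell^3\Pr(K=\ell)\,\cE(\phi)$, which is \eqref{Abound}.

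Now let $f=h(n,0)-h(0,0)$, and let $\phi$ be the cutoff of radius $n$ at $(n,0)$. For $-N/2<i\le N/2$ and $w=(i,0)$, set
$$j_i=2\,\E\big[\varepsilon_wr_w^+\,\mathbf 1\{\text{the up-tower of $w$ contains the origin of the cylinder}\}\big].$$
By translation invariance, $\sum_ij_i=j$ and
$$\E[G_\phi f]=\sum_ij_i\,\big(\phi(n+i,0)-\phi(i,0)\big).$$
The factor in parentheses equals $1$ for $|i|\le\sqrt n$ and always lies in $[-1,1]$. Also $|j_i|\le C\Pr(K\ge|i|)\le CM/|i|^3$ for $i\neq0$. Hence $|\E[G_\phi f]-j|\le CM/n$, which is at most $|j|/2$ if $C_0$ is large enough. Lemma~\ref{bog}, \eqref{Abound} and \eqref{cutoff} give $j^2/4\le CM\Var(f)/\log n$, as required.
\end{proof}

It remains to control $M$.

\vspace{.1in}
\noindent{\em Proof of Theorem~\ref{main}.}
By Lemma~\ref{key}, it suffices to show that $M\le C$. By Lemma~\ref{commute}(a), we may do so at $\theta=0$. There $a=b=(2-2\Delta)^{-1/2}$, which is at most $1$ because $\Delta\le1/2$.

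Consider the finite cylinder with rows $-Y,\dots,Y$ and weight $\prod_yW(g_y,g_{y+1})e^{V\sigma(g_y,g_{y+1})}$. As $Y\to\infty$, the distribution of $[g_0]$ converges to the one given by \eqref{measure}, by the Perron--Frobenius theorem. The logarithm of the weight is a linear function of $h$ plus
$$\frac{\log a}4\sum_{pq}(h(p)-h(q))^2,$$
where $pq$ runs over the diagonals of the squares. Since $\log a\le0$, each term is a concave function of a height difference. So the hypothesis of Lemma~\ref{azuma} holds.

If $k$ given consecutive bonds of row $0$ have the same sign, then the height difference across them deviates from its mean $s_1k$ by at least $\delta k$. Applying Lemma~\ref{azuma} and letting $Y\to\infty$, we get $\Pr(K=k)\le2k\,e^{-\delta^2k/8}$. Hence $M\le C$.
\qed

\vspace{.1in}
\noindent{\em Proof of Theorem~\ref{third}.}
Let $X$ be the maximum in the statement. The function $\xi(x)=h(x,0)-s_1x$ has period $N$. Let $\bar\xi$ be its average. By convexity and translation invariance, $\E|\xi(x)-\bar\xi|^3\le X$ for every $x$. Along a run of length $\ell$, the function $\xi$ is monotone with steps of size at least $\delta$. So the sum of $|\xi-\bar\xi|^3$ over the sites of the run is at least $\ell^4/C$. Each site lies in at most two runs, and therefore
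$$M=\frac1N\,\E\sum_{\text{runs $I$ of row }0}\operatorname{length}(I)^4\ \le\ CX .$$
Let $n=\lfloor N/2\rfloor$. If $n<C_0M$, then $X\ge N/C$ and we are done. Otherwise Lemma~\ref{key} gives
$$X^{2/3}\ \ge\ \Var\big(h(n,0)-h(0,0)\big)\ \ge\ \frac{\log n}{CX},$$
so $X\ge(\log N)^{3/5}/C$.
\qed

\vspace{.1in}
\noindent{\em Proof of Corollary~\ref{plane}.}
The field factors in \eqref{measure} telescope. So, for large $N$, the conditional distribution on a fixed finite set, given the other heights, is proportional to the six-vertex weight. This property passes to the limit. So do translation invariance, the slope and the variance bound, since height differences are bounded local functions.

Suppose two sites $z,z'$ of the same row both have $\Var(h(\cdot)-h(0))<\frac{\alpha\kappa}4\log n$. Then $\Var(h(z)-h(z'))<\alpha\kappa\log n$ by the triangle inequality, so $|z-z'|\le\max(n_0,n^\alpha)$. Thus each row contains $O(n^\alpha)$ such sites.
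\qed

\vspace{.1in}
\noindent{\em Proof of Corollary~\ref{xxz}.}
Identify a row with its sequence of signs, and take $a=b$ and $V=0$. Then $T$ is symmetric, and $s_2=0$ because $\sigma$ is antisymmetric. The zero-field transfer matrix commutes with the XXZ Hamiltonian of the same $\Delta$~\cite{mcw,su}. The ground state in each sector is unique and positive, so it is the Perron vector of $T$. Its square is therefore the distribution of the signs of a row under $\mu_{N,(m/N,0)}$, and Theorem~\ref{main} applies.
\qed

\section{Concluding Remarks}

We have proved the lower half of the predicted logarithmic law. A matching upper bound at nonzero slope remains open, as does convergence to the Gaussian free field. For $1/2<\Delta<1$, Lemma~\ref{key} reduces the logarithmic lower bound to a bound on the third moment of the length of a run, which we have not obtained. For general weights, Corollary~\ref{plane} leaves a sparse set of exceptional sites. One way to remove it would be to show that the drift is nonzero at the original weights, and not only somewhere on their curve. Finally, our arguments use translation invariance, and it would be interesting to extend them to fixed boundary conditions, such as those of alternating sign matrices.

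\begin{thebibliography}{99}\small

\bibitem{ad} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43, 1978.

\bibitem{ba} R. J. Baxter. \emph{Exactly Solved Models in Statistical Mechanics}. Academic Press, 1982.

\bibitem{vb} H. van Beijeren. Exactly solvable model for the roughening transition of a crystal surface. \emph{Phys. Rev. Lett.} 38, 1977.

\bibitem{bb} A. Borodin and A. Bufetov. An irreversible local Markov chain that preserves the six vertex model on a torus. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 2017.

\bibitem{cpst} N. Chandgotia, R. Peled, S. Sheffield and M. Tassy. Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$. \emph{Comm. Math. Phys.} 387, 2021.

\bibitem{cep} H. Cohn, N. Elkies and J. Propp. Local statistics for random domino tilings of the Aztec diamond. \emph{Duke Math. J.} 85, 1996.

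\bibitem{dhlrr} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi and G. Ray. Logarithmic variance for the height function of square-ice. \emph{Comm. Math. Phys.} 396, 2022.

\bibitem{dkmo} H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara. Delocalization of the height function of the six-vertex model. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{gmt} A. Giuliani, V. Mastropietro and F. L. Toninelli. Non-integrable dimers: universal fluctuations of tilted height profiles. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{gl} A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406, 2025.

\bibitem{gp} A. Glazman and R. Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{ho} R. Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.

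\bibitem{kos} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163, 2006.

\bibitem{la} P. Lammers. Height function delocalisation on cubic planar graphs. \emph{Probab. Theory Related Fields} 182, 2022.

\bibitem{ll} B. Laslier and E. Lubetzky. Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope. Preprint, 2024.

\bibitem{lrs} M. Luby, D. Randall and A. Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31, 2001.

\bibitem{mcw} B. M. McCoy and T. T. Wu. Hydrogen-bonded crystals and the anisotropic Heisenberg chain. \emph{Nuovo Cimento B} 56, 1968.

\bibitem{mw} N. D. Mermin and H. Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17, 1966.

\bibitem{mrst} S. Miracle, D. Randall, A. P. Streib and P. Tetali. Algorithms for sampling 3-orientations of planar triangulations. arXiv:1202.4945, 2012.

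\bibitem{np} M. Nicoletti and L. Petrov. Irreversible Markov dynamics and hydrodynamics for KPZ states in the stochastic six vertex model. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{os} S. Ott and F. Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. Preprint, 2025.

\bibitem{sh} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

\bibitem{su} B. Sutherland. Two-dimensional hydrogen bonded crystals without the ice rule. \emph{J. Math. Phys.} 11, 1970.

\bibitem{syy} B. Sutherland, C. N. Yang and C. P. Yang. Exact solution of a model of two-dimensional ferroelectrics in an arbitrary external electric field. \emph{Phys. Rev. Lett.} 19, 1967.

\bibitem{to} F. L. Toninelli. A $(2+1)$-dimensional growth process with explicit stationary measures. \emph{Ann. Probab.} 45, 2017.

\end{thebibliography}

\end{document}
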